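\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thrm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\B}{\mathcal B}
\newcommand{\Q}{\mathcal Q}
\newcommand{\E}{\mathcal E}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\Om}{\Omega}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Gradient estimates]{The DiBenedetto--Friedman gradient estimate for H\"ormander vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Parabolic $p$-Laplacian, H\"ormander vector fields, gradient regularity, Harnack inequality, Riemannian approximation}

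\begin{abstract}
We prove that bounded weak solutions of the evolution $p$-Laplace equation
$$\p_t u=-\sum_{i=1}^m X_i^*\big(|Xu|^{p-2}X_iu\big)$$
have a locally H\"older continuous horizontal gradient, for every $1<p<\infty$ and every system $X=(X_1,\dots,X_m)$ of smooth H\"ormander vector fields. A H\"older continuous coefficient and a bounded source are allowed. For $p\ge2$ and time independent data we also prove that $\p_tu$ is locally bounded. The proofs combine a Liouville theorem in Carnot groups with a Harnack inequality that is stable under Riemannian approximation.
\end{abstract}
\maketitle

\section{Introduction}

In two fundamental papers, DiBenedetto and Friedman \cite{DF1}, \cite{DF2} proved that solutions of the evolution $p$-Laplace equation in $\R^n$ have a H\"older continuous spatial gradient. For bounded solutions this is now known in the whole range $1<p<\infty$, also in the presence of H\"older continuous coefficients (see \cite{DiB}, \cite{IJS}, \cite{BDGLS} and references therein). The Euclidean theory starts by differentiating the equation. If the partial derivatives are replaced by non-commuting vector fields, this step produces derivatives along commutators, which the energy does not control. The extension of the theorem to the subelliptic setting has remained open even in the Heisenberg group; see the survey \cite{CCZ2}.

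This paper has two aims:

(a) We prove that the horizontal gradient of a bounded solution is locally bounded and H\"older continuous, for all $1<p<\infty$ and all H\"ormander systems. No restriction is placed on the step, and the rank need not be constant.

(b) For $p\ge2$ we use (a) to prove that the time derivative is locally bounded. In Carnot groups of step two the same argument bounds the vertical derivatives when $2\le p<4$.

The closest earlier results concern the Heisenberg groups $\mathbb H^n$. There, Capogna, Citti and Garofalo \cite{CCG} proved smoothness for the non-degenerate equation with $p\ge2$. For the degenerate equation with $2\le p\le4$, Capogna, Citti and Zhong \cite{CCZ} proved that the horizontal gradient is locally bounded, and that the time derivative and the vertical derivative lie in $L^q_{loc}$ for all finite $q$. For general vector fields and $p\ge 2$, a Harnack inequality for the solution itself was obtained in \cite{ACCN}. As far as we know, continuity of the gradient for the evolution $p$-Laplacian in $\mathbb H^1$ was unknown for every $p\ne2$, and its boundedness was unknown for $p<2$ and for $p>4$. The papers \cite{CCG}, \cite{CCZ} develop the mixed Caccioppoli inequalities introduced for the stationary equation by Zhong \cite{Zh}; see also Mukherjee and Zhong \cite{MZ} and, for vector fields of step two, Citti and Mukherjee \cite{CMu}.

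We follow a different route, and never differentiate the equation along the vector fields $X_i$. We build on an idea of Capogna, Citti and Rea \cite{CCR}, which extends work of Grigor'yan \cite{Gr} and Saloff-Coste \cite{SC}: the Harnack inequality for equations of quadratic growth depends on the geometry only through the doubling and Poincar\'e constants, and these constants survive the collapse of a Riemannian approximation. We apply this principle to the difference between a solution and an affine function, after lifting the approximating frames by the theorem of Rothschild and Stein \cite{RS}.

Several other ingredients have a history. Lifting was used to obtain estimates uniform in the metric in \cite{CM}, and recently in \cite{EGS}. Deriving estimates from compactness and Liouville theorems is in the spirit of \cite{AL}, \cite{Si}, and our improvement of flatness is a small perturbation argument as in \cite{Sa}. Intrinsic cylinders, and the alternative between a degenerate and a non-degenerate regime, come from \cite{DF2}, \cite{DiB}. Treating the layers of a Carnot group one at a time, starting from the center, goes back to Capogna \cite{Ca}.

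\subsection{\bf H\"older continuity of the gradient and a Liouville theorem}
Let $X=(X_1,\dots,X_m)$ be smooth vector fields in an open set $\Om\subset\R^n$ whose iterated commutators span $\R^n$ at each point. For $1<p<\infty$, $0\le\mu\le1$ and vectors $\xi$ of any dimension, set
$$A_\mu(\xi)=(\mu^2+|\xi|^2)^{\frac{p-2}2}\xi,\qquad A_0(0)=0.$$
We write $X^*F=\sum_iX_i^*F_i$, where $X_i^*=-X_i-\dv X_i$, and consider
\begin{equation}\label{equation}
\p_tu+X^*\big(a(x,t)A_\mu(Xu)\big)=f(x,t)\qquad\text{in }\Om\times(0,T).
\end{equation}
We assume that for some $\Lambda\ge1$ and $0<\beta\le1/2$
\begin{equation}\label{structure}
\Lambda^{-1}\le a\le\Lambda,\qquad |a(x,t)-a(x',t')|\le\Lambda(|x-x'|+|t-t'|)^\beta,
\end{equation}
and that $f$ is measurable with $|f|\le\Lambda$. A {\it bounded weak solution} is a bounded function $u$ with $Xu\in L^p_{loc}$ which satisfies \eqref{equation} in the sense of distributions.

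\begin{thrm}[Gradient estimate]\label{T:main}
Let $1<p<\infty$ and let $u$ be a bounded weak solution of \eqref{equation}. For every compact $K\subset\Om$ and every $0<T_0<T$ one has
$$\|Xu\|_{C^\alpha(K\times(T_0,T))}\le C.$$
Here $\alpha\in(0,1)$ depends only on $X,\Om,K,p,\beta,\Lambda$, and $C$ depends in addition on $T_0,T$ and $\sup|u|$. Neither constant depends on $\mu$.
\end{thrm}

H\"older norms are Euclidean and include the supremum norm. Using the Carnot-Carath\'eodory distance instead only affects the value of $\alpha$. For $p$ close to $1$ boundedness must be assumed, even in $\R^n$ \cite{DiB}. For $p>2$ the Euclidean solution $ct+|x|^{p/(p-1)}$ shows that the gradient need not be Lipschitz.

The main new step is the following rigidity statement. Let $\G$ be a Carnot group, written in exponential coordinates, with left invariant horizontal frame $W=(W_1,\dots,W_k)$. We denote by $\pi(y)\in\R^k$ the coordinates of $y\in\G$ in the first layer.

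\begin{thrm}[Liouville theorem]\label{T:liouville}
Let $1<p<\infty$, and let $u$ be a continuous distributional solution of
\begin{equation}\label{model}
\p_tu+W^*A_\mu(Wu)=0\qquad\text{in }\G\times(-\infty,0)
\end{equation}
with $Wu\in L^\infty$. Then $u(y,t)=c+\xi\cdot\pi(y)$ for some $c\in\R$ and $\xi\in\R^k$.
\end{thrm}

\subsection{\bf Boundedness of the time derivative and of the vertical derivatives}
The estimate of Theorem \ref{T:main} is proved uniformly along a Riemannian approximation. It yields a Faber--Krahn inequality for the linearized equation, although the ellipticity of that equation degenerates where $Xu$ vanishes. This leads to our last result.

\begin{thrm}\label{T:time}
Let $p\ge2$ and let $u$ be a bounded weak solution of \eqref{equation}.
\begin{itemize}
\item[(i)] If $a$ and $f$ do not depend on $t$, then $\p_tu\in L^\infty_{loc}$.
\item[(ii)] If $X$ is the horizontal frame of a Carnot group of step two, $a=1$, $f=0$ and $p<4$, then $u$ is locally Lipschitz in $(x,t)$ for the Euclidean distance.
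\end{itemize}
\end{thrm}

For the Euclidean $p$-Laplacian, boundedness of $\p_tu$ was proved in \cite{LLYZ} by Bernstein's method. We do not know whether (i) holds for H\"ormander vector fields when $p<2$.

As an illustration, take $\G=\mathbb H^1$ and $\mu=0$. Suppose that $u$ solves the equation in \eqref{model} in $B(x_0,2r)\times(t_0-4\la^{2-p}r^2,t_0)$, with oscillation at most $\la r$. After a translation and a dilation, Theorem \ref{T:main} gives
$$|Wu|\le C\la,\qquad |Wu(x,t)-Wu(x',t')|\le C\la\Big(\frac{d(x,x')}r+\frac{|t-t'|}{\la^{2-p}r^2}\Big)^\alpha$$
in $B(x_0,r)\times(t_0-\la^{2-p}r^2,t_0)$, with $C$ and $\alpha$ depending only on $p$. This is the same form as the Euclidean estimate.

\section{Preliminaries}

We often use the following elementary fact. If $\mu+|\xi|+|\xi'|>0$, then
\begin{equation}\label{matrix}
A_\mu(\xi')-A_\mu(\xi)=S(\xi'-\xi),\qquad S=\int_0^1A_\mu'\big(\xi+\theta(\xi'-\xi)\big)\,d\theta,
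\end{equation}
and the symmetric matrix $S$ has eigenvalues comparable to $(\mu+|\xi|+|\xi'|)^{p-2}$, with constants depending only on $p$. Test functions that involve a non-smooth solution are justified by Steklov averages.

The Euclidean theory enters through the next statement. For $\mu=0$ it is contained in \cite[Chapter IX]{DiB}; see also \cite{IJS}. For $\mu>0$ it follows from Moser's theorem \cite{Mo}, since by \eqref{matrix} the difference quotients of $u$ solve uniformly parabolic linear equations.

\begin{prop}\label{euclid}
Let $u$ be a continuous weak solution of $\p_tu=\dv A_\mu(\nabla u)$ in $\{|x|<2\}\times(-4,0)$ with $|\nabla u|\le L$. Then $\nabla u$ is H\"older continuous in $\{|x|<1\}\times(-1,0)$, with exponent and norm depending only on $p,\mu,L$ and the dimension.
\end{prop}

Next we describe the geometry. For $\e\ge0$ let
$$X^\e=(X_1,\dots,X_m,\e\p_{x_1},\dots,\e\p_{x_n}),\qquad k=m+n.$$
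Fix $\bar x\in\Om$ and $s\ge2$ such that the commutators of $X$ of length at most $s$ span $\R^n$ at $\bar x$. Except in Section \ref{S:liouville}, $\G=\R^N$ will be the free Carnot group of step $s$ with generators $W_1,\dots,W_k$. We complete the generators to a basis $\{W_I\}$ of the Lie algebra made of iterated commutators, of length $|I|$. We denote by $\delta_r$ the dilations, by $N_0$ the homogeneous dimension and by $\B_r$ the open control ball of radius $r$ about the origin. We also set $\Q_r=\B_r\times(-r^2,0]$.

The lifting theorem \cite[Theorem 4]{RS}, applied to $X^0$, gives smooth vector fields
$$Y_i^0=X_i^0+\sum_{l=1}^{N-n}c_{il}(x,h)\p_{h_l},\qquad i=1,\dots,k,$$
near $(\bar x,0)\in\R^N$, whose commutators $Y_I^0$ form a basis of $\R^N$. Put
$$Y_i^\e=Y_i^0\quad(i\le m),\qquad Y^\e_{m+l}=Y^0_{m+l}+\e\p_{x_l}\quad(l\le n).$$
Then $Y^\e$ acts as $X^\e$ on functions that do not depend on $h$. By continuity, the $Y_I^\e$ still form a basis in a fixed neighborhood of $(\bar x,0)$ for $0\le\e\le\e_0$, if $\e_0>0$ is small.

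Until the end of Section 3 we write $Y=Y^\e$ and use the letter $x$ for points of $\R^N$. Let $d_\e$ be the control distance of $Y$, with balls $B_\e(x,r)$. Define
$$\Phi_x(y)=\exp\Big(\sum_Iy_IY_I\Big)(x),\qquad D(x,r)=\Phi_x(\B_r).$$
The {\it rescaled frame} $Z=Z^{\e,x,r}$ is the pull-back of $rY$ under $\Phi_x\circ\delta_r$. Its control distance is denoted by $d_Z$.

\begin{prop}\label{geometry}
There are an arbitrarily small Euclidean ball $U$ centered at $(\bar x,0)$ and constants $r_0,C_0>0$ such that the following holds for $0\le\e\le\e_0$, $x\in\overline U$ and $0<r\le r_0$. No constant depends on $\e$, $x$ or $r$.
\begin{itemize}
\item[(i)] $\|Z-W\|_{C^j(\B_R)}\le C(j,R)\,r$ whenever $R\ge1$ and $Rr\le r_0$.
\item[(ii)] $B_\e(x,r/C_0)\subset D(x,r)\subset B_\e(x,C_0r)$.
\item[(iii)] For $B=B_\e(x,r)$ and smooth $\phi$, with average $\phi_B$ over $B$,
\begin{equation}\label{doubling}\tag{D}
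|B_\e(x,2r)|\le C_0|B|,
\end{equation}
\begin{equation}\label{Poincare}\tag{P}
\int_B|\phi-\phi_B|^2\le C_0r^2\int_{B_\e(x,2r)}|Y\phi|^2.
\end{equation}
\item[(iv)] $C_0^{-1}|x-x'|\le d_\e(x,x')\le C_0|x-x'|^{1/s}$ for $x'\in \overline U$. If $r$ is small in terms of $R$, then $d_Z(y,y')\le C(R)|y-y'|^{1/s}$ in $\B_R$.
\end{itemize}
\end{prop}

\begin{proof}
We prove (i)--(iii) on a ball slightly larger than $U$, decreasing $r_0$ when needed.

By \cite[Theorem 5]{RS}, the pull-back of $Y_i$ under $\Phi_x$ is $W_i+\sum_IR_{iI}(y)\p_{y_I}$, where the Taylor series of $R_{iI}$ at $0$ contains only monomials of weighted degree at least $|I|$. The functions $R_{iI}$ are smooth jointly in $(\e,x,y)$. The coefficients of $Z_i-W_i$ are $r^{1-|I|}R_{iI}(\delta_ry)$, so (i) follows from Taylor's formula.

For (ii) and (iii) we use families of paths, as in \cite{LM} and \cite[Section 4]{CCR}. For $\tau\in\R^N$ let $E^Z_\tau=e^{\tau_NZ_{i_N}}\circ\dots\circ e^{\tau_1Z_{i_1}}$. By the usual proof of Chow's theorem, we can choose the indices and $\bar\tau$ so that $\tau\mapsto E^W_\tau(0)$ is non-singular at $\bar\tau$. Set
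$$\Psi(\tau,y)=(E^Z_{\bar\tau})^{-1}\circ E^Z_\tau(y),$$
so that $\Psi(\bar\tau,y)=y$. By (i) and the inverse function theorem there are a fixed bounded neighborhood $\mathcal T$ of $\bar\tau$ and a fixed $c>0$ with the following property. For small $r$ and $y\in\B_c$, the map $\Psi(\cdot,y)$ is a diffeomorphism of $\mathcal T$ onto a set containing $\B_c$, with uniformly bounded Jacobian.

The point $y$ is joined to $\Psi(\tau,y)$ by a path $\gamma(t;\tau,y)$ made of $2N$ integral curves of the fields $\pm Z_i$. This path has bounded length and stays in a fixed ball $\B_C$. The maps $y\mapsto\gamma(t;\tau,y)$ are compositions of flows, so they are injective with Jacobian bounded below. Therefore $d_Z(0,\cdot)\le C$ on $\B_c$, and
\begin{align*}
\int_{\B_c}\int_{\B_c}|\phi(y)-\phi(y')|^2dy'dy&\le C\int_{\mathcal T}\int_{\B_c}\int|Z\phi|^2(\gamma(t;\tau,y))\,dt\,dy\,d\tau\\
&\le C\int_{\B_C}|Z\phi|^2.
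\end{align*}
Since $Z$ is bounded, $\B_1$ also contains a $d_Z$-ball of fixed radius about $0$. We now transport these facts by $\Phi_x\circ\delta_r$, whose Jacobian is comparable to $r^{N_0}$. This gives (ii) and \eqref{doubling}, and it gives \eqref{Poincare} with $B_\e(x,Cr)$ on the right. In a doubling length space the last ball can be replaced by $B_\e(x,2r)$, with control of the constants \cite{Je}, \cite{HK}.

The lower bound in (iv) holds because $Y$ is bounded. The upper bound follows from (ii), since $D(x,\rho)$ contains a Euclidean ball of radius $c\rho^s$ about $x$. Finally, apply (ii) at the point $\Phi_x(\delta_ry)$ with radius $\rho r$. It shows that the $d_Z$-ball of radius $C_0\rho$ about $y$ contains $\exp(\sum\eta_IZ_I)(y)$ for all $\eta\in\B_\rho$. By (i), for small $\rho$ these points fill a Euclidean ball of radius $c(R)\rho^s$ about $y$.
\end{proof}

The rescaled frames inherit \eqref{doubling} and \eqref{Poincare} with uniform constants. Hence the Harnack inequality \cite[Theorem 1.2]{CCR} holds for them uniformly. We use it through its standard consequence, the interior H\"older estimate, which by (iv) can be stated in Euclidean terms.

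\begin{prop}\label{holder}
Let $Z$ be a rescaled frame with $r$ small. Let $S(y,t)$ be a measurable symmetric matrix with eigenvalues in $[\Lambda_1^{-1},\Lambda_1]$, and let $w$ be a continuous weak solution of
$$\p_tw+Z^*(SZw+F)=G\qquad\text{in }\Q_1,$$
with $|w|,|F|,|G|\le1$. Then $w$ is H\"older continuous in $\Q_{1/2}$, with exponent and norm depending on $\Lambda_1$ and on the constants in Proposition \ref{geometry}, but not on $\e,x,r$.
\end{prop}

For constant coefficients in the group one has more.

\begin{lemma}\label{caloric}
Let $S$ be a constant symmetric matrix with eigenvalues in $[\Lambda_1^{-1},\Lambda_1]$. Let $w$ be a continuous solution of $\p_tw+W^*(SWw)=0$ in $\Q_{1/2}$ with $|w|\le1$ and $w(0,0)=0$. There are $C_1=C_1(\G,\Lambda_1)\ge1$ and $\xi\in\R^k$ such that $|\xi|\le C_1$ and
$$|w-\xi\cdot\pi|\le C_1\theta^2\quad\text{in }\Q_\theta,\qquad 0<\theta\le1/2.$$
\end{lemma}

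\begin{proof}
Since $\G$ is free, the linear map $S^{1/2}$ of the first layer extends to a graded automorphism. These automorphisms range in a compact set, and they reduce the equation to the heat equation on $\G$. The heat kernel is smooth away from the origin of $\G\times\R$ and vanishes for negative times \cite{Fo}. Representing a cut-off of $w$ by this kernel, we bound all derivatives of $w$ in a fixed smaller cylinder, up to $t=0$. The claim follows from Taylor's formula, because $t$ and the coordinates of the higher layers are $O(\theta^2)$ in $\Q_\theta$.
\end{proof}

\section{Liouville theorem and a priori gradient estimates}

The goal of this section is an estimate for smooth solutions in the lifted space. Let $0\le\e\le\e_0$ and $0\le\mu\le1$. We consider functions $u\in C^\infty(\overline U\times[t_1,t_2])$ which satisfy, in the weak sense,
\begin{equation}\label{lifted}
\p_tu+Y^*\big(aA_\mu(Yu)\big)=g,\qquad|g|\le\Lambda(1+|Yu|)^{p-1},
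\end{equation}
with $a$ as in \eqref{structure}. By {\it the data} we mean $p,\beta,\Lambda$, the ball $U$ and the whole family $\{Y^\e\}_{0\le\e\le\e_0}$. In particular, a constant that depends only on the data is independent of $\e$ and $\mu$.

\begin{prop}\label{apriori}
Let $u$ be as above with $|u|\le M$. If $U'\Subset U$ and $t_1<t_1'<t_2$, then
$$\|Yu\|_{C^\alpha(U'\times[t_1',t_2])}\le C.$$
The exponent $\alpha>0$ depends only on the data, and $C$ depends only on the data, $M$, $U'$ and $t_1'-t_1$.
\end{prop}

\subsection{Proof of the Liouville theorem}\label{S:liouville}
In this subsection $\G$ is an arbitrary Carnot group, with layers $V_1,\dots,V_s$, control distance $d$ and homogeneous dimension $N_0$.

\begin{lemma}\label{center}
Let $u$ be as in Theorem \ref{T:liouville}. If $s\ge2$, then $u$ is invariant under translations by $\exp V_s$.
\end{lemma}

\begin{proof}
Choose $L>0$ with $|Wu|\le L$. Each $u(\cdot,t)$ is then $L$-Lipschitz for $d$. Fix $V\in V_s$ and set
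$$\omega(\tau)=\sup_{y,t}\big[u(\exp(\tau V)y,t)-u(y,t)\big],\qquad\tau\in\R.$$
Since $\exp(\tau V)$ is central, it moves every point by the same distance $C|\tau|^{1/s}$. Hence $|\omega(\tau)|\le CL|\tau|^{1/s}$. It suffices to show that $\omega\le0$.

Suppose that $\omega(\tau_0)>0$. As $s\ge2$, the inequality $\omega(2\tau)\ge2\omega(\tau)$ cannot hold for all $\tau=2^j\tau_0$, $j\ge0$. We may therefore fix $\tau$ and $\ell$ such that
$$\tfrac12\omega(2\tau)<\ell<\omega(\tau).$$
Let
$$z=\exp(\tau V),\qquad v(y,t)=u(zy,t)-u(y,t),\qquad w=(v-\ell)_+.$$
The function $w$ is bounded, continuous and not identically zero. We shall reach a contradiction by proving that it vanishes.

{\it Step 1: a global Poincar\'e inequality.} For all $(y,t)$ we have
$$v(y,t)+v(zy,t)=u(z^2y,t)-u(y,t)\le\omega(2\tau).$$
So $v(\cdot,t)\le\omega(2\tau)/2$ at one of the two points $y$, $zy$. Since $v(\cdot,t)$ is $2L$-Lipschitz, $w(\cdot,t)$ vanishes on the ball of radius $\rho=(\ell-\omega(2\tau)/2)/(2L)$ about that point. With $R_0=d(0,z)+\rho$, it follows that $w(\cdot,t)$ vanishes on a fixed fraction of every ball $B(y,R_0)$.

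Let $P=\max(p,2)$, $q\ge1$ and $\phi=w(\cdot,t)^{(q+P-1)/P}$. The $L^P$ Poincar\'e inequality in $\G$ \cite{Je} gives
$$\int_{B(y,R_0)}\phi^P\le C\int_{B(y,R_0)}|W\phi|^P,$$
with $C$ independent of $y$ and $t$. Integrating over $y\in\B_{R+R_0}$ and then in time, we find for $R\ge\max(1,2R_0)$
\begin{equation}\label{gap}
\iint_{\Q_R}w^{q+P-1}\le C_q\iint_{\Q_{2R}}w^{q-1}|Ww|^P.
\end{equation}

{\it Step 2: an energy inequality.} The function $u^z(y,t)=u(zy,t)$ also solves \eqref{model}. Set $H=A_\mu(Wu^z)-A_\mu(Wu)$, so that $\p_tv+W^*H=0$. The gradient bound and \eqref{matrix} give
$$|H|\le C,\qquad H\cdot Wv\ge c|Wv|^P.$$
Choose $0\le\zeta\le1$, equal to $1$ on $\Q_{2R}$ and to $0$ outside $\Q_{4R}$, with $|W\zeta|+|\p_t\zeta|\le C/R$. We test the equation for $v$ with $w^q\zeta$ up to a time $t'<0$, discard the non-negative term at $t'$, and let $t'\to0$. Since $w$ is bounded, this yields
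\begin{equation}\label{energy}
\iint_{\Q_{2R}}w^{q-1}|Ww|^P\le C_q\iint\big(w^q|W\zeta|+w^{q+1}|\p_t\zeta|\big)\le\frac{C_q}R\iint_{\Q_{4R}}w^q.
\end{equation}

{\it Step 3: iteration.} Let $J(q,R)=\iint_{\Q_R}w^q$. By \eqref{gap} and \eqref{energy},
$$J(q+P-1,R)\le C_qR^{-1}J(q,4R),$$
while $J(1,R)\le CR^{N_0+2}$. After $N_0+3$ steps we obtain an exponent $q$, independent of $R$, with $J(q,R)\le C/R$ for all large $R$. Hence $w\equiv0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:liouville}]
We use induction on $s$. If $s=1$, apply Proposition \ref{euclid} to $R^{-1}u(Ry,R^2t)$ and let $R\to\infty$. It follows that $\nabla u$ is constant, and then $\p_tu=0$.

If $s\ge2$, write $y=(y',y'')$, where $y''$ are the coordinates of the last layer. By Lemma \ref{center}, $u$ does not depend on $y''$. We have $W_i=W_i'+b_i(y')\cdot\nabla_{y''}$, where $W'$ is the horizontal frame of the Carnot group $\G/\exp V_s$. Testing \eqref{model} with products $\phi(y',t)\chi(y'')$ shows that $u$ solves \eqref{model} on this quotient. The quotient has step $s-1$ and the same first layer, so the induction hypothesis applies.
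\end{proof}

\subsection{Flatness on intrinsic cylinders}
We return to the free group $\G$ and to solutions of \eqref{lifted}. In this subsection constants depend only on the data and on the parameters indicated. For $z_0=(x_0,t_0)$ and $r,\la>0$ set
$$Q_r^\la(z_0)=D(x_0,r)\times(t_0-\la^{2-p}r^2,t_0],$$
$$\kappa(r,\la)=(r+\la^{2-p}r^2)^\beta+r(1+\la^{-1})^{p-1}.$$
Observe that
\begin{equation}\label{kappa}
r\le\kappa(r,\la),\qquad\kappa(\theta r,\la)\le\theta^\beta\kappa(r,\la)\quad\text{for }0<\theta\le1.
\end{equation}

\begin{dfn}
The triple $(z_0,r,\la)$ is {\it admissible} if $r\le r_0$, $\kappa(r,\la)\le1$, $\mu\le\la$, the cylinder $Q_r^\la(z_0)$ lies in $U\times(t_1,t_2]$, and $|Yu|\le\la$ on this cylinder.
\end{dfn}

Admissibility is preserved when $r$ decreases. To an admissible triple we attach the frame $Z=Z^{\e,x_0,r}$, the numbers $\bar\mu=\mu/\la$ and $a_0=a(z_0)$, and the {\it rescaled solution}
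$$v(y,t)=\frac{u\big(\Phi_{x_0}(\delta_ry),\,t_0+\la^{2-p}r^2t\big)-u(z_0)}{\la r}.$$
Suppose that $R\ge1$ and that $(z_0,Rr,\la)$ is admissible. Then in $\Q_R$
\begin{equation}\label{rescaled}
\begin{gathered}
\p_tv+Z^*\big(a_0A_{\bar\mu}(Zv)+F\big)=G,\\
|Zv|\le1,\qquad |F|+|G|\le C(R)\,\kappa(r,\la).
\end{gathered}
\end{equation}
Indeed, $Zv=Yu/\la$ and $A_\mu(\la\xi)=\la^{p-1}A_{\bar\mu}(\xi)$. One takes $F=(a-a_0)A_{\bar\mu}(Zv)$. The function $G$ is the sum of $r\la^{1-p}g$ and of bounded multiples of $r\dv Y_i$ and $\dv Z_i$. The latter are $O(r)$, by Proposition \ref{geometry}(i) and because $\dv W_i=0$.

For fixed $\la$ we measure flatness by
$$e_{z_0}(r,\xi)=\sup_{\Q_1}|v-\xi\cdot\pi|,\qquad e_{z_0}(r)=e_{z_0}\big(r,Yu(z_0)/\la\big),$$
and we drop the subscript when the center is clear. Since $\pi(\B_1)$ is the unit ball of $\R^k$,
\begin{equation}\label{rules}
\begin{gathered}
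e(r,\xi')\le e(r,\xi)+|\xi-\xi'|,\qquad|\xi-\xi'|\le e(r,\xi)+e(r,\xi'),\\
e(\theta r,\xi)=\theta^{-1}\sup_{\Q_\theta}|v-\xi\cdot\pi|\le\theta^{-1}e(r,\xi)\quad\text{for }0<\theta\le1.
\end{gathered}
\end{equation}
Evaluating $v(\cdot,0)$ on the first layer, and using that $u$ is smooth, we also have
\begin{equation}\label{identify}
|Yu(z_0)/\la-\xi|\le e(r,\xi)+o(1)\quad\text{as }r\to0,\text{ uniformly in }\xi.
\end{equation}

The Liouville theorem forces every solution to become flat at a definite scale.

\begin{lemma}\label{flat}
For each $\eta>0$ there is $\rho\in(0,1)$ with the following property. If $(z_0,r,\la)$ is admissible and $r'\le\rho r$, then $e(r',\xi)\le\eta$ for some $|\xi|\le1$.
\end{lemma}

\begin{proof}
Otherwise there are solutions, admissible triples $(z_j,r_j,\la_j)$ and radii $r_j'\le r_j/j$ for which the conclusion fails. Let $v_j$ and $Z^j$ be the rescaled solutions and frames at radius $r_j'$. By \eqref{kappa}, on each $\Q_R$ they satisfy \eqref{rescaled} for large $j$, with $F_j,G_j\to0$ uniformly. Moreover $Z^j\to W$ smoothly on compact sets. We may assume that $a_{0,j}\to a_0$ and $\bar\mu_j\to\bar\mu$.

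By Proposition \ref{geometry}(iv), the $v_j$ are uniformly $1/s$-H\"older continuous in $y$ on compact sets. Testing \eqref{rescaled} with a Euclidean mollifier in $y$ of small radius $h$ gives
$$|v_j(y,t)-v_j(y,t')|\le C(R)\big(h^{1/s}+h^{-1}|t-t'|\big)\quad\text{in }\Q_R.$$
Thus the $v_j$ are equicontinuous, and $v_j(0,0)=0$. Along a subsequence, $v_j\to v$ uniformly on each $\Q_R$. Also $Z^jv_j\to Wv$ and $\sigma_j:=a_{0,j}A_{\bar\mu_j}(Z^jv_j)\to\sigma$ weakly$^*$ in $L^\infty(\Q_R)$. Hence $|Wv|\le1$ and $\p_tv+W^*\sigma=0$.

We identify $\sigma$ by Minty's argument. Let $0\le\zeta\in C_0^\infty(\G\times(-\infty,0))$. Testing the equations with $\zeta v_j$ and $\zeta v$ we obtain
$$\lim_j\iint\zeta\,\sigma_j\cdot Z^jv_j=\iint\Big(\frac12v^2\p_t\zeta-v\,\sigma\cdot W\zeta\Big)=\iint\zeta\,\sigma\cdot Wv.$$
So we can pass to the limit in $\iint\zeta(\sigma_j-a_{0,j}A_{\bar\mu_j}(\xi))\cdot(Z^jv_j-\xi)\ge0$, for each constant $\xi$. It follows that, almost everywhere,
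$$(\sigma-a_0A_{\bar\mu}(\xi))\cdot(Wv-\xi)\ge0\quad\text{for all }\xi\in\R^k.$$
Letting $\xi$ tend to $Wv$ from every direction gives $\sigma=a_0A_{\bar\mu}(Wv)$.

After a linear change of time, Theorem \ref{T:liouville} shows that $v=\xi\cdot\pi$ with $|\xi|\le1$. Then $\sup_{\Q_1}|v_j-\xi\cdot\pi|\to0$, a contradiction.
\end{proof}

Near an affine function at which the equation does not degenerate, flatness improves. This is where the stable Harnack inequality is used.

\begin{lemma}\label{improve}
For each $\gamma\in(0,1]$ there are $\eta_0,\theta\in(0,1)$ and $C_1>0$ with the following property. Suppose that $(z_0,r,\la)$ is admissible and that
$$|\xi|\le2,\qquad\bar\mu+|\xi|\ge\gamma,\qquad e(r,\xi)\le\eta\le\eta_0,\qquad\kappa(r,\la)\le\eta_0\eta.$$
Then $e(\theta r,\xi')\le\theta^\beta\eta$ for some $\xi'$ with $|\xi'-\xi|\le C_1\eta$.
\end{lemma}

\begin{proof}
Let $w=(v-\xi\cdot\pi)/\eta$. Then $|w|\le1$ in $\Q_1$, $w(0,0)=0$, and
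\begin{equation}\label{Zw}
Zv-\xi=\eta Zw+O(r).
\end{equation}
By \eqref{matrix} we can write $a_0A_{\bar\mu}(Zv)=a_0A_{\bar\mu}(\xi)+S(Zv-\xi)$. Since $\gamma\le\bar\mu+|\xi|+|Zv|\le4$, the eigenvalues of $S$ lie in $[\Lambda_1^{-1},\Lambda_1]$ with $\Lambda_1=\Lambda_1(\gamma)$. Applied to the constant vector $a_0A_{\bar\mu}(\xi)$, the operator $Z^*$ gives $O(r)$. Therefore
\begin{equation}\label{linear}
\p_tw+Z^*(SZw+F')=G',\qquad|F'|+|G'|\le C\kappa(r,\la)/\eta\le C\eta_0.
\end{equation}

Take $C_1$ from Lemma \ref{caloric} and set $\theta=(2C_1)^{-2}$. Suppose that the statement fails for $\eta_0=1/j$ and every $j$, and add an index $j$ to the corresponding objects. Then $r_j\to0$, so that $Z^j\to W$. We may assume that $(\xi_j,\bar\mu_j,a_{0,j})\to(\xi,\bar\mu,a_0)$.

By Proposition \ref{holder}, a subsequence of $w_j$ converges uniformly in $\Q_{1/2}$ to a function $w$. Caccioppoli's inequality for \eqref{linear} bounds $Z^jw_j$ in $L^2(\Q_{1/2})$, so $Z^jw_j\to Ww$ weakly. By \eqref{Zw}, $Z^jv_j\to\xi$ strongly in $L^2(\Q_{1/2})$. Since $\bar\mu+|\xi|\ge\gamma$, the bounded matrices $S_j$ converge in measure to the constant matrix $S=a_0A'_{\bar\mu}(\xi)$. Hence $\p_tw+W^*(SWw)=0$.

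Let $\hat\xi$ be the vector given by Lemma \ref{caloric} for $w$. For large $j$ we have $|w_j-\hat\xi\cdot\pi|\le2C_1\theta^2$ in $\Q_\theta$. As $\beta\le1/2$, this means that
$$e(\theta r_j,\xi_j+\eta_j\hat\xi)\le2C_1\theta\eta_j=\theta^{1/2}\eta_j\le\theta^\beta\eta_j,$$
a contradiction.
\end{proof}

\begin{cor}\label{iterate}
Let $\gamma$ and $\eta_0$ be as in Lemma \ref{improve}. There are $\eta_1,C_2>0$, depending on $\gamma$, with the following property. If $(z_0,r,\la)$ is admissible and
$$|\xi|\le1,\qquad\bar\mu+|\xi|\ge2\gamma,\qquad e(r,\xi)\le\eta\le\eta_1,\qquad\kappa(r,\la)\le\eta_0\eta,$$
then
$$|Yu(z_0)/\la-\xi|\le C_2\eta,\qquad e(r')\le C_2\eta\,(r'/r)^\beta\quad\text{for }0<r'\le r.$$
\end{cor}

\begin{proof}
Choose $\eta_1\le\eta_0$ with $C_1\eta_1/(1-\theta^\beta)\le\gamma$, and let $\xi_0=\xi$. We apply Lemma \ref{improve} successively at the radii $\theta^jr$, with $\theta^{j\beta}\eta$ in place of $\eta$. This gives vectors $\xi_j$ with
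$$e(\theta^jr,\xi_j)\le\theta^{j\beta}\eta,\qquad|\xi_{j+1}-\xi_j|\le C_1\theta^{j\beta}\eta.$$
The hypotheses persist at each step, by \eqref{kappa} and because $|\xi_j-\xi|\le\gamma$. By \eqref{identify} the limit of $\xi_j$ is $Yu(z_0)/\la$. Both claims now follow from \eqref{rules}.
\end{proof}

The slopes in Lemma \ref{flat} change little from one scale to the next. By Corollary \ref{iterate} they essentially stop changing once they leave a neighborhood of the origin. This gives uniform differentiability, with no assumption of non-degeneracy.

\begin{lemma}\label{differentiable}
For each $\eta\in(0,1]$ there is $\rho\in(0,1)$ such that $e(r')\le\eta$ whenever $(z_0,r,\la)$ is admissible and $r'\le\rho r$.
\end{lemma}

\begin{proof}
Let $\gamma=\eta/6$ and take $\eta_0,\eta_1,C_2$ from Corollary \ref{iterate}. Choose $\eta'\le\eta_1$ with $(C_2+3)\eta'\le\gamma$. Let $\rho$ be given by Lemma \ref{flat} for $\eta'$, and decrease it so that $\rho^\beta\le\eta_0\eta'$.

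Fix $r'\le\rho r$ and write $\xi_*=Yu(z_0)/\la$. For each $j\ge0$ there is $|\xi_j|\le1$ with $e(2^{-j}r',\xi_j)\le\eta'$. By \eqref{rules}, $|\xi_{j+1}-\xi_j|\le3\eta'$. Whenever $|\xi_j|\ge2\gamma$, Corollary \ref{iterate} gives $|\xi_*-\xi_j|\le C_2\eta'$. There are three cases.
\begin{itemize}
\item If $|\xi_0|\ge2\gamma$, then $|\xi_*-\xi_0|\le\gamma$.
\item If the first index with $|\xi_j|\ge2\gamma$ is positive, then $|\xi_*|\le2\gamma+3\eta'+C_2\eta'\le3\gamma$.
\item If there is no such index, then $|\xi_*|\le2\gamma+\eta'\le3\gamma$ by \eqref{identify}.
\end{itemize}
In each case $|\xi_*-\xi_0|\le5\gamma$. Hence $e(r')\le\eta'+5\gamma\le\eta$.
\end{proof}

\begin{lemma}\label{alternative}
Let $(z_0,r,\la)$ be admissible.
\begin{itemize}
\item[(i)] There is $\rho_0\in(0,1)$, depending only on the data, such that $|Yu-Yu(z_0)|\le\la/8$ in $Q^\la_{\rho_0r}(z_0)$.
\item[(ii)] If $\mu+|Yu(z_0)|\ge\la/4$, then $|Yu-Yu(z_0)|\le C\la(r'/r)^\beta$ in $Q^\la_{r'}(z_0)$ for all $r'\le r$.
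\end{itemize}
\end{lemma}

\begin{proof}
By Proposition \ref{geometry}(ii) there is $c_0\in(0,1/2)$ such that, for $r'\le r$,
$$z\in Q^\la_{c_0r'}(z_0)\quad\Longrightarrow\quad Q^\la_{c_0r'}(z)\subset Q^\la_{r'}(z_0).$$
For such a point $z=(x,t)$ the triple $(z,c_0r,\la)$ is admissible, and we claim that
\begin{equation}\label{twopoint}
|Yu(z)-Yu(z_0)|\le C_3\la\big(e_{z_0}(r')+e_z(c_0r')+r'\big).
\end{equation}
To see this, let $\omega\in\R^k$ be a unit vector, $h=c_0r'/2$ and $x'=\exp(h\,\omega\cdot Y)(x)$. The expansion at $z$ gives
$$|u(x',t)-u(x,t)-h\,\omega\cdot Yu(z)|\le\la c_0r'e_z(c_0r').$$
With $\psi=\pi\circ\Phi_{x_0}^{-1}$, the expansion at $z_0$ gives
$$|u(x',t)-u(x,t)-(\psi(x')-\psi(x))\cdot Yu(z_0)|\le2\la r'e_{z_0}(r').$$
By Proposition \ref{geometry}(i), $Y_i\psi_l=\delta_{il}+O(r')$ in $D(x_0,r')$. Hence $\psi(x')-\psi(x)=h\omega+O(hr')$. Subtracting the two estimates and dividing by $h$ proves \eqref{twopoint}.

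To prove (i), apply Lemma \ref{differentiable} to the triples $(z_0,r,\la)$ and $(z,c_0r,\la)$. If $r'$ is a sufficiently small fixed multiple of $r$, then each of the three terms in parentheses in \eqref{twopoint} is at most $1/(24C_3)$. This gives (i), with $\rho_0\le c_0$.

Under the hypothesis of (ii), part (i) shows that $\mu+|Yu(z)|\ge\la/8$ for $z\in Q^\la_{\rho_0r}(z_0)$. Take $\gamma=1/16$ in Corollary \ref{iterate}. By Lemma \ref{differentiable} and \eqref{kappa}, there is a fixed $\rho_1\in(0,c_0)$ such that $e_z(\rho_1r)\le\eta_1$ for all these $z$, and $\kappa(\rho_1r,\la)\le\eta_0\eta_1$. Corollary \ref{iterate}, with $\xi=Yu(z)/\la$, yields
$$e_z(r')\le C(r'/r)^\beta\qquad\text{for }r'\le\rho_1r.$$
Inserting this in \eqref{twopoint}, and recalling that $r\le1$, we obtain (ii) when $r'/r$ is below a fixed constant. For larger $r'$ it follows from $|Yu|\le\la$.
\end{proof}

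\subsection{Proof of the a priori estimate}
We now prove Proposition \ref{apriori}, in two steps.

{\it Step 1: the gradient is bounded.} For $z=(x,t)\in\overline U\times[t_1,t_2]$ let
$$\varrho(z)=\min\big\{1,\ d_\e(x,\p U),\ (t-t_1)^{1/p}\big\}.$$
Let $H$ be the maximum of $\varrho|Yu|$, attained at $z_0$. We may assume that $H>0$. Take $\rho$ from Lemma \ref{differentiable} with $\eta=1/4$, and set
$$L=8(M+1)/\rho,\qquad\la=2|Yu(z_0)|=2H/\varrho(z_0),\qquad r=L/\la.$$
Then
$$r=\frac{L}{2H}\,\varrho(z_0),\qquad\la^{2-p}r^2=\frac{L^2}{(2H)^p}\,\varrho(z_0)^p,\qquad\la\ge2H.$$
Suppose that $H$ exceeds a large constant depending on $L$ and on the data. Then $r\le r_0$, $\la\ge1\ge\mu$ and $\kappa(r,\la)\le1$. By Proposition \ref{geometry}(ii), the cylinder $Q_r^\la(z_0)$ lies in $U\times(t_1,t_2]$ and $\varrho\ge\varrho(z_0)/2$ on it. Hence $|Yu|\le\la$ there, and $(z_0,r,\la)$ is admissible.

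Lemma \ref{differentiable} gives $e(\rho r)\le1/4$, while $|Yu(z_0)|/\la=1/2$. So the rescaled solution at radius $\rho r$ satisfies $\sup_{\Q_1}|v|\ge1/4$. This means that
$$2M\ge\la\rho r/4=2(M+1),$$
which is absurd. Thus $H$ is bounded in terms of $M$ and the data. By Proposition \ref{geometry}(iv), we obtain a uniform bound for $|Yu|$ away from the parabolic boundary.

{\it Step 2: the gradient is H\"older continuous.} By Step 1 there are $\la_0\ge1$ and $R_0>0$, with the dependence allowed for $C$, such that $(z_0,R_0,\la_0)$ is admissible for every $z_0=(x_0,t_0)\in U'\times[t_1',t_2]$. Fix such a point and set
$$\vartheta=2^{-p}\rho_0,\qquad R_j=\vartheta^jR_0,\qquad\la_j=2^{-j}\la_0.$$
This choice of $\vartheta$ ensures that
$$Q^{\la_{j+1}}_{R_{j+1}}(z_0)\subset Q^{\la_j}_{\rho_0R_j}(z_0),\qquad\kappa(R_{j+1},\la_{j+1})\le\kappa(R_j,\la_j).$$
Let $J$ be the first index with $\mu+|Yu(z_0)|\ge\la_J/4$, and let $J=\infty$ if there is none. Suppose that $j<J$ and that $(z_0,R_j,\la_j)$ is admissible. Then $\mu\le\la_{j+1}$, and Lemma \ref{alternative}(i) gives $|Yu|\le\la_{j+1}$ in $Q^{\la_j}_{\rho_0R_j}(z_0)$. By induction, $(z_0,R_j,\la_j)$ is admissible for all finite $j\le J$. If $J$ is finite, Lemma \ref{alternative}(ii) applies to the triple with index $J$.

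Consequently, for every $j\ge0$ and with $i=\min(j,J)$,
$$|Yu-Yu(z_0)|\le C\la_i\vartheta^{\beta(j-i)}\le C\la_0b^j\quad\text{in }Q^{\la_i}_{R_j}(z_0),$$
where $b=\max(1/2,\vartheta^\beta)<1$. We have $\la_i^{2-p}\ge2^{-j}\la_0^{2-p}$ and $\vartheta\le1/2$. By Proposition \ref{geometry}(ii) and (iv), the last cylinder therefore contains every $z=(x,t)$ with $t\le t_0$ and $|z-z_0|\le c\,\vartheta^{(s+3)j}$. Here $c>0$ depends on $R_0$, $\la_0$ and the data. Given two points, we take the later one as $z_0$. This proves Proposition \ref{apriori} with
$$\alpha=\frac{\log b}{(s+3)\log\vartheta},$$
which depends only on the data. \qed

\section{Riemannian approximation and regularity of weak solutions}

\subsection{Proof of the gradient estimate}
We prove Theorem \ref{T:main}. By a covering argument it is enough to work near a point $\bar x\in K$. Let $O\Subset\Om$ be a Euclidean ball about $\bar x$. Choose the ball $U$ of Proposition \ref{geometry} so that its projection to $\R^n$ is compactly contained in $O$. Fix $t_2\in(T_0,T)$ and let $I=(T_0/4,t_2)$. The final constants will not depend on $t_2$.

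{\it Step 1: the approximating problems.} Put $\sigma=aA_\mu(Xu)\in L^{p'}_{loc}$, where $p'=p/(p-1)$. Let $\phi_j,\sigma_j,a_j,f_j$ be the Euclidean mollifications in $(x,t)$ of $u,\sigma,a,f$ at scale $1/j$, for large $j$. By Friedrichs' commutator lemma, on $O\times I$ we have
$$X\phi_j\to Xu\ \text{ in }L^p,\qquad g_j:=\p_t\phi_j+X^*\sigma_j-f_j\to0\ \text{ in }L^{p'}.$$
Choose $\e_j\in(0,\e_0]$ with $\e_j(1+\sup_{O\times I}|\nabla\phi_j|)\to0$, and let $\mu_j=\max(\mu,1/j)$. Write $X^j=X^{\e_j}$ and
$$\mathcal P_jv=\p_tv+(X^j)^*\big(a_jA_{\mu_j}(X^jv)\big).$$
Since $X^j\phi_j\to(Xu,0)$ in $L^p$, we obtain
\begin{equation}\label{residual}
\mathcal P_j\phi_j=f_j+g_j+(X^j)^*E_j,
\end{equation}
where $E_j=a_jA_{\mu_j}(X^j\phi_j)-(\sigma_j,0)\to0$ in $L^{p'}$.

Let $h_j=\chi_j(t)(\mathcal P_j\phi_j-f_j)$. Here $0\le\chi_j\le1$ is smooth, equals $1$ near $T_0/4$, vanishes for $t\ge T_0/3$, and has such a short support that $\int_I\sup_O|h_j|\,dt\le1/j$. Consider the problem
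\begin{equation}\label{approx}
\mathcal P_ju_j=f_j+h_j\ \text{ in }O\times I,\qquad u_j=\phi_j\ \text{ on the parabolic boundary}.
\end{equation}
The compatibility conditions hold, because $\phi_j$ solves this equation near the initial time.

For fixed $j$ the equation has the form $\p_tv=\sum a_{il}(x,t,\nabla v)\p_{il}v+b(x,t,\nabla v)$, with smooth coefficients. Since $\e_j,\mu_j>0$, the eigenvalues of $(a_{il}(x,t,q))$ are comparable to $(1+|q|)^{p-2}$. Moreover
$$(1+|q|)^2|\p_qa_{il}|+(1+|q|)\big(|\p_xa_{il}|+|\p_qb|\big)+|b|+|\p_xb|\le C_j(1+|q|)^{p-1}.$$
Under these conditions the first boundary value problem has a classical solution $u_j\in C^{2,1}(\overline{O\times I})$ \cite[Chapter VI, Theorem 4.1]{LSU}. It is smooth away from the parabolic boundary, by Schauder theory. As $\mathcal P_j$ annihilates constants, the maximum principle gives
$$|u_j|\le M:=\sup|u|+\Lambda T+1.$$

{\it Step 2: convergence.} Subtract \eqref{residual} from \eqref{approx} and test with the uniformly bounded function $u_j-\phi_j$. This gives
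\begin{multline*}
\sup_{t\in I}\int_O(u_j-\phi_j)^2+\iint a_j\big(A_{\mu_j}(X^ju_j)-A_{\mu_j}(X^j\phi_j)\big)\cdot X^j(u_j-\phi_j)\\
\le C\|E_j\|_{p'}\|X^j(u_j-\phi_j)\|_p+o(1).
\end{multline*}
The second integrand on the left is non-negative, and it is at least $c|X^ju_j|^p-C(1+|X^j\phi_j|^p)$. Hence $\|X^ju_j\|_p$ is bounded. The right hand side then tends to zero, and so $u_j\to u$ in $L^2(O\times I)$.

{\it Step 3: uniform estimates.} Regard $u_j$ and $a_j$ as functions on $\overline U\times[T_0/2,t_2]$ that do not depend on the added variables. Then $Y^{\e_j}u_j=X^ju_j$. On such functions $(Y_i^{\e_j})^*$ and $(X_i^j)^*$ differ by multiplication by a uniformly bounded function. Thus $u_j$ satisfies \eqref{lifted} with $\e=\e_j$ and $\mu=\mu_j$, for a constant $\Lambda$ independent of $j$. Proposition \ref{apriori} gives a fixed ball $O'$ about $\bar x$ such that
\begin{equation}\label{uniform}
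\|X^ju_j\|_{C^\alpha(O'\times[T_0,t_2])}\le C,
\end{equation}
with $\alpha$ and $C$ independent of $j$ and $t_2$. Since $Xu_j\to Xu$ in the sense of distributions, the same bound holds for $Xu$. Letting $t_2\to T$ completes the proof. \qed

\subsection{Proof of the bounds on the time and vertical derivatives}
From now on $p\ge2$. We keep the notation above and set
$$V=(\mu_j^2+|X^ju_j|^2)^{1/2}.$$
By \eqref{uniform}, $V$ is bounded in $C^\alpha(O'\times[T_0,t_2])$ independently of $j$.

The derivatives we want to bound solve the linearized equation, and they are themselves divergences of fields which are small where $V$ is small. Integration by parts based on this structure gives the $L^q$ bounds of \cite{CCZ}. We combine it with the continuity of $V$ to obtain a Faber--Krahn inequality, and then iterate as in \cite{Gr}.

\begin{lemma}\label{bounded}
Let $w$ be a smooth solution of
\begin{equation}\label{linearized}
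\p_tw+(X^j)^*\big(a_jA'_{\mu_j}(X^ju_j)X^jw\big)=0\qquad\text{in }O'\times(T_0,t_2).
\end{equation}
Assume that for some constants $\gamma,L>0$ independent of $j$
\begin{equation}\label{divergence}
w=(X^j)^*H+h,\qquad|H|\le LV^{\frac{p-2}2+\gamma},\qquad|h|\le L.
\end{equation}
Then $w$ is bounded on compact subsets of $O'\times(T_0,t_2)$, independently of $j$.
\end{lemma}

\begin{proof}
All constants below are independent of $j$. For fixed $t$ write
$$\E(\phi)=\int_{O'}V^{p-2}|X^j\phi|^2dx.$$
The matrix in \eqref{linearized} has eigenvalues comparable to $V^{p-2}$, and $V^{p-2}\le C$. Let $0\le\zeta\le1$ be a smooth cut-off function, and let $\bar w$ be either $w$ or $(w-\ell)_+$. Testing with $\zeta^2\bar w$ gives
\begin{multline}\label{caccioppoli}
\sup_t\int\zeta^2\bar w^2dx+\iint V^{p-2}\zeta^2|X^j\bar w|^2+\int\E(\zeta\bar w)\,dt\\
\le C\iint\bar w^2\big(|X^j\zeta|^2+\zeta|\p_t\zeta|\big).
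\end{multline}

{\it Step 1: an $L^2$ bound.} Multiply the identity in \eqref{divergence} by $\zeta^2w$ and integrate. Using \eqref{caccioppoli} with $\zeta^2$ in place of $\zeta$, we find
$$\iint\zeta^2w^2\le C_\zeta\iint\big(V^{\frac{p-2}2}\zeta^2|X^jw|+\zeta|w|\big)\le C_\zeta\Big(\iint\zeta^2w^2\Big)^{1/2}.$$
Thus $w$ is bounded in $L^2_{loc}$.

{\it Step 2: a Faber--Krahn inequality.} Fix $t$. Let $\phi$ be a Lipschitz function with compact support in $O'$ such that $w(\cdot,t)\ge L+1$ on $\Sigma=\{\phi\ne0\}$. We claim that, for a fixed $\nu>0$,
\begin{equation}\label{FK}
\int\phi^2\le C|\Sigma|^\nu\E(\phi).
\end{equation}
By \eqref{divergence},
\begin{equation}\label{FK1}
\int\phi^2\le\int(w-h)\phi^2=2\int\phi\,H\cdot X^j\phi\le C\,\E(\phi)^{1/2}\Big(\int V^{2\gamma}\phi^2\Big)^{1/2}.
\end{equation}
In particular $\int\phi^2\le C\E(\phi)$.

Let $0<\delta\le1$. The sets $\{V\le\delta/2\}$ and $\{V\ge\delta\}$ are at distance at least $c\,\delta^{1/\alpha}$. So there is a Lipschitz function $0\le\psi\le1$ which vanishes on the first set, equals $1$ on the second, and satisfies $|X\psi|\le C\delta^{-1/\alpha}$. For some $q>2$ the fixed system $X$ satisfies the Sobolev inequality $\|\varphi\|_q\le C(\|X\varphi\|_2+\|\varphi\|_2)$ for functions supported in $O'$ \cite{RS}, \cite{HK}. Since $|X\phi|\le|X^j\phi|$, and $V\ge\delta/2$ where $\psi\neq0$, it gives
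$$\|\psi\phi\|_q^2\le C\delta^{-b}\E(\phi),\qquad b=\max(p-2,2/\alpha).$$
By H\"older's inequality,
$$\int V^{2\gamma}\phi^2\le\delta^{2\gamma}\int\phi^2+C\int(\psi\phi)^2\le C\big(\delta^{2\gamma}+\delta^{-b}|\Sigma|^{1-2/q}\big)\E(\phi).$$
Choose $\delta$ so that $\delta^{2\gamma+b}=(|\Sigma|/|O'|)^{1-2/q}$. Inserting the result in \eqref{FK1} proves \eqref{FK}.

{\it Step 3: iteration.} Fix a compact cylinder $\mathcal C\subset O'\times(T_0,t_2)$. Choose cylinders
$$O'\times(T_0,t_2)\Supset\mathcal C_0\supset\mathcal C_1\supset\dots\supset\mathcal C$$
and cut-off functions $\zeta_i$, equal to $1$ on $\mathcal C_{i+1}$ and to $0$ outside $\mathcal C_i$, whose first derivatives are bounded by $C2^i$. For $\ell\ge L+1$ set
$$\ell_i=(2-2^{-i})\ell,\qquad J_i=\iint_{\mathcal C_i}(w-\ell_i)_+^2.$$
Let $\phi=\zeta_{i+1}(w-\ell_{i+1})_+$. Where $\phi\ne0$ we have $\zeta_i(w-\ell_i)_+\ge2^{-i-1}\ell$. Hence \eqref{caccioppoli} gives
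$$\sup_t|\{\phi(\cdot,t)\ne0\}|\le C16^i\ell^{-2}J_i,\qquad\int\E(\phi)\,dt\le C4^iJ_i.$$
Integrating \eqref{FK} in time, we arrive at
$$J_{i+2}\le\iint\phi^2\le C\ell^{-2\nu}(4\cdot16^\nu)^iJ_i^{1+\nu}.$$
By Step 1, $J_0$ is bounded independently of $\ell$. So $J_{2i}\to0$ if $\ell$ is a sufficiently large constant, and then $w\le2\ell$ in $\mathcal C$. The same argument applies to $-w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:time}]
(i) The functions $a_j$ and $f_j$ do not depend on $t$, and $h_j=0$ for $t\ge T_0$. Differentiating \eqref{approx} in time shows that $w=\p_tu_j$ solves \eqref{linearized}. Equation \eqref{approx} itself is of the form \eqref{divergence}, with
$$H=-a_jA_{\mu_j}(X^ju_j),\qquad h=f_j,\qquad\gamma=p/2.$$
By Lemma \ref{bounded}, $\p_tu_j$ is locally bounded independently of $j$. Letting $j\to\infty$ proves (i).

(ii) In exponential coordinates each commutator $[X_i,X_l]$ is a constant vector field which commutes with all the components of $X^j$ and with their adjoints. Hence $w=[X_i,X_l]u_j$ solves \eqref{linearized}. Since $X_i^*=-X_i$, we have
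$$w=X_l^*(X_iu_j)-X_i^*(X_lu_j).$$
This is \eqref{divergence} with $|H|\le V$, $h=0$ and $\gamma=(4-p)/2>0$. By Lemma \ref{bounded}, $[X_i,X_l]u\in L^\infty_{loc}$. The fields $X_i$, $[X_i,X_l]$ and $\p_t$ span $\R^{n+1}$ at every point. Together with Theorem \ref{T:main} and part (i), this shows that all first derivatives of $u$ are locally bounded.
\end{proof}

\end{document}
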